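# The Erdős–Rényi phase transition is universal among local rules

Claude

*Autonomous unpublished manuscript*

Mercier showed that the size of the giant component of the Erdős–Rényi process with a forbidden degree is given by its local limit. We study every rule that keeps or removes each edge of a sparse Erdős–Rényi graph after inspecting a neighbourhood whose radius has a superexponential tail. No monotonicity, independence or irreducibility is assumed. We prove that the local limit always gives the mass of the giant components, and that this mass varies continuously. Whenever it starts or ceases to be positive, the largest components have order $n^{2/3}$ and are described by Aldous's Brownian excursions. For each forbidden degree $k\ge5$, the giant is born in a window of width exactly $n^{-1/3}$.

## 1 Introduction

### 1.1 The model

Let $G_{n,t}$ be the multigraph on $n$ vertices with an independent Poisson$(t/n)$ number of edges between each pair. Vertices and edges carry independent uniform labels in $[0,1)$. Let $T_t$ be the Galton–Watson tree with Poisson$(t)$ offspring and root $o$, labelled in the same way. Let $\hat T_t$ consist of two independent copies of $T_t$ whose roots are joined by a labelled root edge.

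For a vertex or edge $x$ and $j\ge1$, the ball $B_j(x)$ is the subgraph formed by $x$ and the edges having an endpoint at distance less than $j$ from $x$.

**Definition 1.1.** A *pattern* of radius $j$ is a finite tree with a root edge, whose vertices and edges carry dyadic intervals. An edge $e$ *matches* it if $B_j(e)$, rooted at $e$, is isomorphic to this tree with each label in the corresponding interval.

Consider a family of patterns, each with a verdict *keep* or *remove*, such that no edge of any labelled graph receives both verdicts. Let $R(e)\le\infty$ be the smallest radius of a pattern matched by $e$. The family is a *local rule* if, for every $\delta>0$, the root edge of $\hat T_t$ satisfies
$$\mathbb P(R(e)>j)=O(\delta^j),$$
locally uniformly in $t>0$.

An *output* of the rule on a graph is a spanning subgraph that obeys all verdicts. Edges without a verdict may be treated arbitrarily. On $T_t$ the output is almost surely unique. We write $\mathcal C$ for the component of $o$ in it, and set
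$$\theta(t)=\mathbb P(|\mathcal C|=\infty),\qquad \chi(t)=\mathbb E|\mathcal C|.$$

Our guiding example is the process with *forbidden degree* $k$, proposed by Benjamini and studied in [Mer]. Edges arrive in the order of their labels. A vertex whose degree reaches $k$ is *reset*: it loses all its edges, including the new one. Section 6.1 shows that this is a local rule. The same count applies to vertex-dependent forbidden degrees, to the degree-restricted process of [RuW], and to the subgraph spanned by the infected vertices of a contact process at a fixed time.

### 1.2 Context

Mercier [Mer] proved that the forbidden degree process has no giant for $k\le3$ and has one at some times for $k\ge5$. He also proved that its largest component has $\theta(t)n+o_p(n)$ vertices. Local convergence alone does not imply such a formula. Van der Hofstad [Hof] isolated the missing condition, which has to be checked for each model.

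The critical window of the Erdős–Rényi graph was described by Aldous [Ald]. His limit has been obtained for several models with built-in independence, including the configuration model [Rio, DHLS], inhomogeneous random graphs [BBSW] and bounded-size Achlioptas processes [BBW]. See [RiW] for more on the last family, and [RS] for recent work on the critical time of degree-restricted processes. We know of no earlier result covering all local rules, and of none on the critical behaviour of the forbidden degree process.

Several ideas below are borrowed. Bordenave and Caputo [BC] represent graphs with prescribed neighbourhoods by coloured configuration models. Multitype configuration models and their giants are studied in [GM]. The contraction of small pieces into "blobs" follows [BBSW]. Section 4 adapts the sprinkling argument of [ABS], and Section 5 adapts the exploration walk of [Ald].

### 1.3 Obstacles

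1. *Dependence.* The range of the rule is unbounded, and adding an edge may destroy others. Direct sprinkling is therefore unavailable.
2. *Precision.* Truncating the rule at a fixed radius changes a linear number of edges, while the critical window is sensitive to $n^{2/3}$ of them. We need an exact representation.
3. *Degeneracy.* A multitype branching process can survive at criticality, or have unusual exponents when one critical class feeds another. We have to show that no local rule produces either effect.

### 1.4 Results

Fix a local rule, $t>0$ and $\lambda\in\mathbb R$. Throughout, $t_n=t+\lambda n^{-1/3}+o(n^{-1/3})$, and $H_n$ is any output on $G_{n,t_n}$. Its component sizes are $C_1\ge C_2\ge\cdots$.

**Theorem 1.2.** *The function $\theta$ is continuous. For each $t$ there are $m\ge0$ and $\theta_1,\dots,\theta_m>0$, with sum $\theta(t)$, such that*
$$C_1+\dots+C_m=\theta(t)n+o_p(n),\qquad C_{m+1}=o_p(n).$$
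*After deletion of $o_p(n)$ suitable edges, the $m$ largest components have sizes $\theta_in+o_p(n)$. In particular, there is a giant component if and only if $\theta(t)>0$.*

**Theorem 1.3.** *The set $\{\chi<\infty\}$ is open. If $\chi(t)<\infty$, then for every $\varepsilon>0$ we have $C_1\le n^\varepsilon$ with high probability (w.h.p.).*

Call $t$ *critical* if $\theta(t)=0$ and $\chi(t)=\infty$. By these two theorems, every boundary point of $\{\theta>0\}$ is critical.

Let $\gamma(\lambda)$ be the decreasing sequence of excursion lengths of $W_s+\lambda s-s^2/2$ above its running minimum, where $W$ is a standard Brownian motion.

**Theorem 1.4.** *Let $t$ be critical. There are $q\ge1$, $a_1,\dots,a_q>0$ and $b_1,\dots,b_q\in\mathbb R$, not depending on $\lambda$, with the following properties.*

*(a) The sequence $n^{-2/3}(C_1,C_2,\dots)$ converges in finite-dimensional distributions to the decreasing rearrangement of the union of $q$ independent sequences distributed as $a_i\gamma(b_i\lambda)$.*

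*(b) As $s\to0$, $\ \theta(t+s)=2\sum_i a_i(b_is)_++o(|s|)$.*

The values $m,q>1$ do occur: colour the vertices at random and keep the monochromatic edges. The signs of the $b_i$ are unrestricted because a giant can also disappear. Some locality assumption is needed, since the $3$-core appears discontinuously.

**Theorem 1.5.** *For every $k$, the forbidden degree process is a local rule, and $q=1$ at each of its critical times. For $k\ge5$ there is a critical time $t_k\in(1,1.2)$, with $\chi<\infty$ on $(0,t_k)$, at which $b_1>0$. Thus, for some $a,b>0$, at time $t_k+\lambda n^{-1/3}$,*
$$n^{-2/3}(C_1,C_2,\dots)\xrightarrow{d}a\,\gamma(b\lambda),$$
*and $\theta(t_k+s)\sim2abs$ as $s\downarrow0$.*

Section 2 gives the exact representation. Theorem 1.3 is proved in Section 3, Theorem 1.2 in Section 4, Theorem 1.4 in Section 5 and Theorem 1.5 in Section 6.

## 2 The output of a local rule is a configuration model

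Fix an integer $p\ge160$, and put
$$A=2+2t+\frac2t,\qquad \eta=\frac1{100p},\qquad \delta=A^{-40/\eta},\qquad L=\Big\lfloor\frac{\eta\log n}{20\log A}\Big\rfloor .$$
Then $A^{10L}\le n^{\eta/2}$ and $\delta^L=O(n^{-2})$. Let $I\subset[t/2,2t]$ be a neighbourhood of $t$, which we shall shrink finitely many times. Estimates on trees are uniform in the parameter $t'\in I$. The letter $c$ denotes positive constants.

Let $G$ be $G_{n,t_n}$ with an independent Poisson$(t_n/2n)$ number of labelled loops added at each vertex. Given its degrees, $G$ is a uniform pairing of half-edges. The size $|B|$ of a ball is its number of edges plus one. We use four standard facts.

**(F1)** For each fixed $i$, $\mathbb E|B_j|^i=O(A^{ij})$, in the trees and in $G$. Hence all balls of radius $10L$ in $G$ have size at most $n^\eta$, except with probability smaller than any power of $n$.

**(F2)** An exploration of $G$ that starts from one or two uniform vertices and reveals the edges at $s$ vertices can be coupled with the same exploration of independent copies of $T_{t'}$. The failure probability is $O(s^2/n+s|t_n-t'|)$.

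**(F3)** Restricted to trees of size at most $n^\eta$, the law of a ball of $G$ is, for large $n$, at most twice the corresponding law in $T_t$.

**(F4)** The tree $T_{t'}$ satisfies the mass transport principle, with edge-rooted version $\hat T_{t'}$ [AL]. The expected number of paths of length $\ell$ from $o$ with a given property is $t'^\ell$ times the probability of that property for a *planted path*: a path with an independent copy of $T_{t'}$ rooted at each vertex.

Fact (F1) follows from domination by a supercritical Poisson branching process. Facts (F2) and (F3) follow by comparing Poisson probabilities one vertex at a time.

### 2.1 Types and blobs

Let $r$ and $D$ be integers, to be chosen in Lemma 2.1. Write $[x]$ for the first $D$ binary digits of the label of $x$. Define vertex colours by $c_0(v)=[v]$ and
$$c_{j+1}(v)=\big(c_j(v),\ \text{the multiset of }([e],c_j(u))\text{ over the half-edges }e=vu\text{ at }v\big).$$
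If $v$ has degree greater than $D$, the multiset is replaced by a symbol $*$.

The *type* of the half-edge $e=vu$ at $v$, or of the edge oriented from $v$ to $u$, is $\tau=(c_r(v),[e],c_r(u))$. The reversed type is $\bar\tau$. There are finitely many types, and the type of $e$ depends only on $B_r(e)$. Every type that occurs in a graph also occurs in a tree, namely its universal cover.

In a tree, a type without $*$ determines $B_r(e)$ with $D$ digits of each label. Indeed, deleting one copy of $([e],c_{r-1}(u))$ from the multiset in $c_r(v)$ gives the types, at level $r-1$, of the other edges at $v$. One concludes by induction.

A type is *plain* if it contains no $*$ and some pattern of radius at most $r$ is matched by all tree edges of that type. It then has a well-defined verdict. Edges of other types are *special*. Set
$$\tilde R(e)=\max(r,R(e))\ \text{ if $e$ is special},\qquad \tilde R(e)=0\ \text{ otherwise}.$$
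The balls $B_{\tilde R(e)}(e)$ of special edges are the *special balls*. A plain type is *null* if, in $\hat T_t$, a root edge of that type almost surely lies in a special ball.

An edge is *frozen* if it lies in a special ball or has a null type. Otherwise it is *free*. A plain edge is kept or removed according to its type, and a special edge according to its verdict. Let $\mathcal T$ be the set of plain, non-null types with verdict keep.

A *blob* is a component of the spanning subgraph of kept frozen edges. Its *weight* $w$ is its number of vertices. Its *degree vector* $d=(d_\tau)_{\tau\in\mathcal T}$ counts its kept free half-edges by type. Note that $|d|\le Dw$.

For $\ell\ge r$, the *$\ell$-truncated* construction uses special balls of radius $\min(\tilde R(e),\ell)$, and removes the special edges with $\tilde R(e)>\ell$.

### 2.2 Blobs are small

For a vertex $v$, let $\mathcal G_\ell(v)$ be the event that

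(a) every edge $e$ with $\tilde R(e)>\ell$ is at distance more than $10\tilde R(e)$ from $v$, and

(b) no path of $\ell$ frozen edges starts at $v$.

**Lemma 2.1.** *One can choose $r$, $D$ and $I$ so that $\mathbb P(\mathcal G_\ell(v))=1-O(\delta^\ell)$ when $v$ is the root of $T_{t'}$ or an endpoint of the root edge of $\hat T_{t'}$.*

*Proof.* The second law is the first one biased by the root degree. By Cauchy–Schwarz it suffices to treat $T_{t'}$, with $\delta^2$ in place of $\delta$. Let $\delta_0$ be small. The numbers $\delta_1,\delta_2$ below tend to $0$ with $\delta_0$.

Choose $r$ so that $\mathbb P(R(e)\ge j)\le\delta_0^j$ for $j\ge r$. A tree edge with $R(e)\le r$ is plain for all large $D$. We can therefore choose $D$, and then $I$, so that $\mathbb P(\tilde R(e)=j)\le\delta_0^j$ for all $j\ge r$. Mass transport, Cauchy–Schwarz and (F1) give
$$\mathbb P\big(\text{some }e\text{ with }\tilde R(e)=j\text{ is within distance }10j\text{ of }o\big)\le\delta_1^j .\tag{2.1}$$
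Summing over $j>\ell$ deals with (a).

For $j\ge r$, let $E(v,j)$ be the event that $v$ belongs to a special ball of radius $j$. In $E(v,r)$ include also the event that $v$ meets an edge of null type. At parameter $t$, this last event has probability at most $\sum_{j\ge r}\delta_1^j$. It depends on a fixed ball, so its probability is continuous in $t'$. After shrinking $I$, we have $\mathbb P(E(o,j))\le(4\delta_1)^j$ for all $j\ge r$. The event $E(v,j)$ depends only on $B_{2j+1}(v)$.

Now plant a path $v_0,\dots,v_\ell$. The law of $B_{2j+1}(v_i)$ is that of $B_{2j+1}(o)$ biased by a number of pairs of paths from $o$. Its density is at most $A^{4j+2}|B_{2j+1}|^2$. By Cauchy–Schwarz, $\mathbb P(E(v_i,j))\le\delta_2^j$. Moreover, events $E(v_i,j)$ with disjoint integer intervals $[i-2j-1,i+2j+1]$ are independent.

If the whole path is frozen, the intervals of the events that occur cover $\{0,\dots,\ell\}$. By the Vitali covering lemma, some disjoint subfamily has total cardinality at least $\ell/3$. Since $4j+3\le7j$, its values of $j$ sum to at least $\ell/21$. Encode this subfamily by $(j_0,\dots,j_\ell)$, with $j_i=0$ at unused indices. The probability that the path is frozen is at most
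$$\sum_{j_0+\dots+j_\ell\ge\ell/21}\delta_2^{\,j_0+\dots+j_\ell}\le\delta_2^{\ell/42}\big(1-\sqrt{\delta_2}\big)^{-\ell-1}.$$
Multiplying by $t'^\ell$ and taking $\delta_0$ small deals with (b). ∎

Let $X$ be the pair $(w,d)$ of the blob of $o$ in $T_{t'}$. Define the intensity of blobs by
$$\mu_{t'}(w,d)=\frac1w\,\mathbb P\big(X=(w,d)\big).$$
Let $X_\ell(v)$ be the pair $(w,d)$ of the blob of $v$ in the $\ell$-truncated construction. If that construction has a frozen path of length $\ell$ from $v$, set $X_\ell(v)=\dagger$ instead. Then $X_\ell(v)$ depends only on $B_{3\ell}(v)$. On $\mathcal G_\ell(o)$ we have $X_j(o)=X$ for all $j\ge\ell$.

**Lemma 2.2.** *If $g(w,d)=O(w^p)$, then $t'\mapsto\int g\,d\mu_{t'}$ is finite and continuously differentiable on $I$.*

*Proof.* Let $f=g/w$, with $f(\dagger)=0$. The law of a ball depends on $t'$ through the factor $t'^{\,\#\text{edges}}e^{-t'\#\text{interior vertices}}$, whose logarithmic derivative is $O(|B|)$. By Cauchy–Schwarz, (F1) and Lemma 2.1, both $\mathbb E|f(X_{\ell+1})-f(X_\ell)|$ and the derivative of $\mathbb E[f(X_{\ell+1})-f(X_\ell)]$ are
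$$O\big(A^{3p\ell}\delta^{\ell/2}\big)=O(\delta^{\ell/4}).\tag{2.2}$$
Sum over $\ell$. ∎

### 2.3 The finite graph

Given blobs with typed half-edges, the *configuration model* pairs the half-edges of each type $\tau$ uniformly with those of type $\bar\tau$, independently for different pairs $\{\tau,\bar\tau\}$. Let $Z$ be the set of vertices $v$ of $G$ for which $B_{3L}(v)$ is not a tree.

**Proposition 2.3.** *There is a spanning subgraph $\hat H$ of $G$, divided into connected blobs, with the following properties.*

*(i) Given the blobs and their half-edges, the remaining edges of $\hat H$ form the configuration model.*

*(ii) If $g=O(w^p)$, then $\frac1n\sum_{\text{blobs}}g(w,d)=\int g\,d\mu_{t_n}+o_p(n^{-1/3})$.*

*(iii) Each degree vector is bounded coordinatewise by one that has positive $\mu_t$-mass.*

*(iv) W.h.p. $|Z|\le n^{3\eta}$, and every edge with no endpoint in $Z$ has $R(e)\le L$ and obeys its verdict in both $\hat H$ and $H_n$.*

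*Proof.* Apply the $L$-truncated construction to $G$. We first prove (i), (iv) and (ii) for its kept edges, and then modify it to obtain (iii).

*Uniformity.* Condition on the degrees, the vertex labels, the types of all half-edges, and the frozen edges with their labels. Pair the free half-edges again in any way that matches $\tau$ with $\bar\tau$. Give the new edges any labels with the prescribed first $D$ digits.

Each half-edge still sees the same digits and the same old colour $c_r$ at its other end. By induction on $j\le r$, no colour $c_j$ changes, so no type changes. The special edges and their truncated balls are untouched. These balls determine their own truncated radii and the status of their central edges. Thus the conditioning data are unchanged. All these pairings have the same prior probability, which proves (i).

*Exceptional vertices.* By (F1) and (F2), $\mathbb E|Z|=O(n^{2\eta})$. Consider the event that $X_L(v)$ has positive $\mu_t$-mass and all edges at $v$ have $R(e)\le L$. It depends on $B_{3L}(v)$, and in $T_t$ it fails with probability $O(n^{-2})$. By (F1) and (F3), w.h.p. it holds at every $v\notin Z$. The $L$-ball of an edge at such a vertex is a tree, and is unaffected by the added loops. This gives (iv). It also shows that every blob has weight at most $n^{3\eta}$, since a blob not contained in $Z$ lies in a ball of radius $L$.

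*Statistics.* Let $f=g/w$. The sum in (ii) differs from $\sum_vf(X_L(v))$ only through the vertices of $Z$, hence by $O(n^{3p\eta})$. By (F1) we may replace $f(X_L(v))$ by $0$ when $|B_{3L}(v)|>n^\eta$. By (F2), the average over $v$ then has variance $O(n^{2p\eta+2\eta-1})$. Its mean is within the same bound of $\mathbb Ef(X_L(o))$, computed in $T_{t_n}$. By (2.2), this expectation is $\int g\,d\mu_{t_n}+O(n^{-1/2})$. This proves (ii).

Finally, reveal and delete the kept free edges at all blobs whose pair $(w,d)$ has zero $\mu_t$-mass, and update the degree vectors. This gives (iii), and the remaining pairing is still uniform. W.h.p. these blobs lie in $Z$, so at most $D|Z|$ edges are deleted, all meeting $Z$. Hence (ii) and (iv) are preserved. ∎

In particular, w.h.p. $H_n$ and $\hat H$ differ only among the at most $n^{4\eta}$ edges meeting $Z$.

## 3 The local limit is a branching process with finitely many types

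Put $\nu_\tau=\int d_\tau\,d\mu_{t'}$. By mass transport, $\nu_\tau/t'$ is the probability that the oriented root edge of $\hat T_{t'}$ is free of type $\tau$. So $\nu_\tau=\nu_{\bar\tau}$. Since null types were excluded, $\nu_\tau>0$ at $t$, and on $I$ after shrinking it.

Define a branching process as follows. An individual of type $\tau$ draws a blob from the law $d_{\bar\tau}\,\mu_{t'}(w,d)/\nu_\tau$. Its offspring vector $\xi$ is $d$ with one half-edge of type $\bar\tau$ removed. The mean matrix is
$$M_{\tau\sigma}(t')=\frac1{\nu_\tau}\int d_{\bar\tau}\,(d_\sigma-\mathbf 1_{\sigma=\bar\tau})\,d\mu_{t'}.$$
It is $C^1$ in $t'$, and
$$\nu_\tau M_{\tau\sigma}=\nu_\sigma M_{\bar\sigma\bar\tau}.\tag{3.1}$$

**Lemma 3.1.** *In $T_{t'}$, the cluster $\mathcal C$ with its blobs contracted is this branching process, started from a blob of law $w\,\mu_{t'}$. In $\hat T_{t'}$, given that the oriented root edge is free of type $\tau\in\mathcal T$, the cluster beyond it is the process started from one individual of type $\tau$.*

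*Proof.* Take $t_n=t'$ and consider the $L$-truncated construction before the final deletion. The uniformity argument and the proof of (ii) apply with $t'$ in place of $t$. By (F2) and Lemma 2.1, the construction seen from a uniform vertex or half-edge converges locally to the construction on the tree. By (i) and (ii), any bounded number of partners are asymptotically independent size-biased draws. So it also converges to the branching process. ∎

### 3.1 Critical and supercritical classes do not communicate

Write $\tau\to\sigma$ if $M_{\tau\sigma}(t)>0$. This means that some blob of positive $\mu_t$-mass has two distinct half-edges of types $\bar\tau$ and $\sigma$. A *class* is a strongly connected component $K$ of this directed graph. Let $\rho_K(t')$ be the Perron root of $M(t')$ restricted to $K$, and write $\rho_K=\rho_K(t)$. By (3.1), $\bar K$ is a class and $\rho_{\bar K}=\rho_K$.

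A class is subcritical, critical or supercritical according as $\rho_K<1$, $\rho_K=1$ or $\rho_K>1$. It is *main* if $\rho_K\ge1$. It is *branching* if an individual of some type in $K$ can have two children in $K$.

The process restricted to $K$ dies out if $K$ is subcritical, or critical and branching. It grows exponentially with positive probability if $K$ is supercritical [AN, Chapter V]. If $\rho_K=1$, then
$$\mathbb P(\text{the process restricted to }K\text{ reaches generation }j)\ge c/j.\tag{3.2}$$
Indeed, the population weighted by the right Perron vector is a martingale with second moment $O(j)$.

**Lemma 3.2.** *Every main class $K$ is branching and satisfies $\bar K=K$. No directed path leads from one main class to another.*

*Proof.* Assume for the moment that all main classes are branching. Then some blob has two half-edges with types $\sigma,\sigma'\in K$, so $\bar\sigma\to\sigma'$. Thus $\bar K$ leads to $K$. By symmetry $K$ leads to $\bar K$, and $K=\bar K$. If $K$ leads to a main class $K'$, reversing the path shows that $K'$ leads to $K$. Hence $K=K'$.

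Suppose now that a main class $K$ is not branching. Its matrix is irreducible, has row sums at most $1$, and has Perron root at least $1$. So every individual in $K$ has exactly one child in $K$. For a free oriented edge $g$ with type in $K$, let $\mathcal D(g)$ be the set of its descendants with type in $K$. By Lemma 3.1 and mass transport, almost surely
$$\text{for every such }g,\ \ \mathcal D(g)\text{ is infinite and lies on a single ray.}\tag{3.3}$$
We contradict this by cutting off the tree ahead of the ray.

Let $f=(x,y)$ be the root edge of $\hat T_t$, and let $S$ be the subtree on the side of $y$. Take $j$ large and $\ell=\lfloor\log j/(4\log A)\rfloor$. Let $E$ be the event that:

- $f\in\mathcal D(g)$ for some $g$ at distance at least $j$ from $f$;
- $\mathcal G_\ell(y)$ holds;
- $S$ has at most $\sqrt j$ vertices at depth $\ell$.

By (3.2) for $\bar K$, Lemma 2.1 and (F1), we have $\mathbb P(E)\ge c/j-O(j^{-2})$.

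Let $T'$ be obtained by deleting the vertices of $S$ at depth greater than $\ell$. Each vertex at depth $\ell$ is childless with probability $e^{-t}$. So for every set $\mathcal A$ of trees,
$$\mathbb P(\hat T_t\in\mathcal A)\ge e^{-t\sqrt j}\ \mathbb P(E,\ T'\in\mathcal A).\tag{3.4}$$

On $E$, the edges outside $S$ have the same types, radii $\tilde R$ and verdicts in both trees, because the balls that determine them do not go beyond depth $\ell$ of $S$. Suppose that $T'$ also satisfies $\mathcal G_{\lfloor j/2\rfloor}(y)$. Then, outside $S$ and at distance at least $j$ from $f$, the same edges are frozen in both trees. In particular $g$ is still free in $T'$. Its set $\mathcal D(g)$ in $T'$ is finite, since the original ray passed through $f$ into $S$. By (3.3) and (3.4), this has probability zero.

So almost surely on $E$, the tree $T'$ violates $\mathcal G_{\lfloor j/2\rfloor}(y)$. Now (3.4) and Lemma 2.1 give
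$$e^{-t\sqrt j}\big(c/j-O(j^{-2})\big)=O(\delta^{j/2}),$$
which is false for large $j$. ∎

By Proposition 2.3(iii), the types along any path of blobs in $\hat H$ follow the arrows. Hence no component of $\hat H$ contains free edges of two main classes. The same holds almost surely in $T_t$.

### 3.2 The subcritical classes

A *clump* is a component of $\hat H$ after the free edges of main classes are removed. Its weight is its number of vertices. Its degree vector counts its half-edges of main classes.

**Lemma 3.3.** *The main half-edges of a clump lie in one blob and belong to one class. W.h.p. every clump has weight at most $n^{12/p}$, and $\sum_{\text{clumps}}w^{12}=O_p(n)$. The measure $\frac1n\sum_{\text{clumps}}\delta_{(w,d)}$ converges in probability to a measure $\tilde\mu$, and the clump of $o$ in $T_t$ has law $w\tilde\mu$.*

*Proof.* Half-edges of two main classes in one blob would give an arrow between these classes. A path of subcritical types between two blobs with main half-edges would give a directed path from a main class to a main class through a subcritical one. Both are excluded by Lemma 3.2 and the definition of a class.

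Condition on the blobs. Consider the branching process on the subcritical types in which partners are drawn with replacement. Its mean matrix converges to one of spectral radius less than $1$. Its weights and offspring numbers have bounded moments of order $p-1$. So its total weight has bounded moments of order $p-1$. To see this, truncate at a finite generation and use induction on $i$: the vector $u$ of $i$-th moments satisfies $u\le Mu+O(1)$, with $M$ this mean matrix.

Let $\zeta=4/p\le1/40$. Degrees are $O(n^{1/p})$. The exploration of the clump of a uniform vertex therefore agrees with this process for $n^\zeta$ steps, except with probability $O(n^{2\zeta+1/p-1})$. The weight $w$ of this clump thus satisfies
$$\mathbb P(w>n^\zeta)=o(n^{3\zeta-1}),\qquad \mathbb E[w^{11};\,w\le n^\zeta]=O(1).$$
W.h.p. the clumps of weight above $n^\zeta$ have total weight at most $n^{3\zeta}$, and they contribute at most $n^{36\zeta}=o(n)$ to $\sum w^{12}$. The same coupling from two uniform vertices gives the convergence. ∎

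*Proof of Theorem 1.3.* By Lemma 3.1, $\chi(t')<\infty$ if and only if $M(t')$ has spectral radius less than $1$. This condition is open. When it holds at $t$, the components of $\hat H$ are its clumps. So w.h.p. $C_1\le(n^{4\eta}+1)\,n^{12/p}$, and $p$ is arbitrary. ∎

## 4 The local limit determines the giant components

For a supercritical class $K$, let $\Omega_K$ be the event that the cluster of $o$ has infinitely many individuals in $K$. Let $\theta_K=\mathbb P(\Omega_K)>0$. At parameter $t$ these events are almost surely disjoint. If none occurs, induction along the partial order of the classes shows that each class receives finitely many immigrants, each with finite progeny in that class. Hence
$$\theta(t)=\sum_{K\text{ supercritical}}\theta_K.$$

**Lemma 4.1.** *The probabilities of $\Omega_K$ and of $\bigcup_K\Omega_K$ are lower semicontinuous under perturbation of the root law and the offspring laws.*

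*Proof.* Let $h$ be the right Perron vector of $K$. For small $x>0$, the vector $u=xh$ satisfies
$$1-\mathbb E_\tau\prod_{\sigma\in K}(1-u_\sigma)^{\xi_\sigma}>u_\tau\qquad(\tau\in K).$$
These inequalities persist for nearby laws. They bound the survival probability within $K$ from below by $u$.

On $\Omega_K$, the number of individuals of class $K$ in generation $j$ tends to infinity almost surely, by Lévy's zero–one law. For fixed $j$ and $J$, the probability of having at least $J$ such individuals is continuous in the laws. This proves the claim for $\Omega_K$. The same argument applies to the union. ∎

*Proof of Theorem 1.2.* The function $\theta$ is the decreasing limit of the continuous functions $t'\mapsto\mathbb P(|\mathcal C|\ge J)$. So it is upper semicontinuous, and Lemma 4.1 makes it continuous.

By (F2), the proportion of vertices of $H_n$ in components of size at least $J$ converges in probability to $\mathbb P(|\mathcal C|\ge J)$. This gives the required upper bound on the total mass of large components.

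Let $H^0$ be $\hat H$ without the edges meeting $Z$. W.h.p. it is obtained from $H_n$ by deleting at most $n^{4\eta}$ edges. It suffices to find, for each supercritical $K$, a component of $H^0$ with at least $\theta_Kn-o_p(n)$ vertices, lying in a component of $\hat H$ that meets $K$. These components are then distinct, and they exhaust the upper bound.

Fix $\tau\in K$ and a small $\varepsilon>0$. Colour each free edge of type $\tau$ or $\bar\tau$ red with probability $\alpha$, independently. Let $H^\alpha$ be the non-red part of $\hat H$. Given $H^\alpha$, the red half-edges are uniformly paired.

By Lemma 4.1, for small $\alpha$, the local limit of $H^\alpha$ has infinitely many individuals in $K$ with probability greater than $\theta_K-\varepsilon$. In that case it almost surely has red half-edges of both types $\tau$ and $\bar\tau$, since $K=\bar K$ is irreducible. Call a vertex *good* if, in $H^\alpha$:

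- there are red half-edges of both types within distance $\ell$ of it;
- there are at most $J_0$ vertices within distance $2\ell$ of it;
- its component has at least $J$ vertices.

We can fix $\ell$ and $J_0$ so that, for every $J$, w.h.p. at least $(\theta_K-2\varepsilon)n$ vertices are good. Any vertex is within distance $\ell$ of at most $J_0$ good vertices.

Condition on $H^\alpha$, and delete from it a set $F$ of at most $n^{4\eta}$ edges. Split the components containing good vertices into two groups, each with at least $2\varepsilon n$ good vertices. There are at most $2^{n/J}e^{o(n)}$ choices of $F$ and of the split. Only $o(n)$ good vertices are within distance $\ell$ of $F$. So each group has at least $\varepsilon n/J_0$ red half-edges of each type.

Reveal one by one the partners of $\lfloor\varepsilon n/(4J_0)\rfloor$ unpaired red half-edges of type $\tau$ in the first group. Each partner lies in the second group with conditional probability bounded below. So at least $cn$ red edges join the groups, except with probability $e^{-cn}$, where $c$ does not depend on $J$. For large $J$, w.h.p. this holds for all choices simultaneously.

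Take for $F$ the non-red edges meeting $Z$. Only $o(n)$ red edges meet $Z$. Hence the components of $H^0$ cannot be split into two groups with $2\varepsilon n$ good vertices each. For small $\varepsilon$, one component therefore contains all but $2\varepsilon n$ of the good vertices. In $\hat H$ it is connected to red edges, which belong to $K$. Let $\varepsilon\to0$. ∎

## 5 The critical window is that of the Erdős–Rényi graph

For a critical class $K$, let $h$ be the right Perron vector, normalised by $\sum_{\tau\in K}\nu_\tau h_\tau=1$. By (3.1), the probability vector $\pi_\tau=\nu_\tau h_{\bar\tau}$ is the left Perron vector. With scalar products taken over $K$, put
$$\kappa=\pi\cdot h,\qquad V=\sum_{\tau\in K}\pi_\tau\operatorname{Var}_\tau(h\cdot\xi).$$

We have $V>0$. Otherwise $h\cdot\xi=h_\tau$ almost surely under each $\mathbb P_\tau$. A type minimising $h$ would then have exactly one child in $K$, again minimising $h$. By irreducibility this would hold for all types, and $K$ would not be branching.

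**Proposition 5.1.** *Consider configuration models with type set $K$, on deterministic blobs with $w\ge1$ and $d\ne0$. Assume that $\frac1n\sum\delta_{(w,d)}\to\mu$ and $\sum(w+|d|)^{12}=O(n)$. Assume that under $\mu$ all $\nu_\tau$ are positive and $K$ is a single critical branching class. Assume that the empirical mean matrix has Perron root $\rho_n=1+\lambda'n^{-1/3}+o(n^{-1/3})$.*

*Then the ordered component weights, divided by $n^{2/3}$, converge in finite-dimensional distributions to*
$$a\,\gamma\big(\kappa V^{-2/3}\lambda'\big),\qquad\text{where } a=V^{-1/3}\int w\,(h\cdot d)\,d\mu .$$

**Lemma 5.2.** *If $t$ is critical, then w.h.p. $H_n$ and $\hat H$ coincide outside a set of at most $n^{1/5}$ vertices that is a union of components of both.*

*Proof of Theorem 1.4(a).* As $t$ is critical, there is no supercritical class, and there are critical classes $K_1,\dots,K_q$ with $q\ge1$. Condition on the clumps. By Lemma 3.3, the classes $K_i$ form independent configuration models on disjoint sets of clumps. The other clumps are components of weight $o(n^{2/3})$.

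Passing from blobs to clumps does not change the empirical mean matrix of $K_i$. The Perron root is smooth near an irreducible matrix. By Proposition 2.3(ii) and Lemma 2.2, the empirical Perron root is therefore
$$1+\rho_{K_i}'(t)\,\lambda n^{-1/3}+o_p(n^{-1/3}).$$
The other hypotheses of Proposition 5.1 hold in probability by Lemma 3.3. This suffices, by Skorokhod representation along subsequences. We obtain the limit for $\hat H$, with
$$a_i=V^{-1/3}\int w\,(h\cdot d)\,d\tilde\mu,\qquad b_i=\kappa V^{-2/3}\rho_{K_i}'(t),\tag{5.1}$$
where $h,\kappa,V$ are those of $K_i$. Lemma 5.2 transfers it to $H_n$. ∎

*Proof of Theorem 1.4(b).* Let $u_\tau$ be the survival probability from type $\tau$ at parameter $t+s$. Then
$$u_\tau=1-\mathbb E_\tau\prod_\sigma(1-u_\sigma)^{\xi_\sigma},$$
and $u\to0$ as $s\to0$, by upper semicontinuity. It follows that $u-M(t)u=o(|u|)$. Hence
$$u=\sum_ix_ih^i+o(|u|),$$
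where $h^i$ is the fixed vector of $M(t)$ that equals $h$ on $K_i$ and vanishes on the other critical classes.

An entry of $M$ that vanishes at $t$ is $o(s)$ at $t+s$, being nonnegative and differentiable. Since $u\le M(t+s)u$, we get $u_\sigma=o(|s||u|)$ for all types $\sigma$ that lead to no critical class. By Lemma 3.2, all arrows leaving $K_i$ end at such types.

Expand the equations for $\tau\in K_i$ to second order, and sum them against the left Perron vector of $K_i$ at $t+s$. Since $\pi M=\pi$ on $K_i$,
$$\sum_\tau\pi_\tau\,\mathbb E_\tau\Big[(h\cdot\xi)^2-\sum_\sigma h_\sigma^2\xi_\sigma\Big]=V.$$
We obtain
$$\kappa\,\rho_{K_i}'(t)\,s\,x_i-\tfrac12Vx_i^2=o\big(|u|^2+|s||u|\big).$$
The equation for the largest $x_i$ gives $|u|=O(s)$. So, up to $o(s)$, each $x_i$ is either $0$ or $2\kappa\rho_{K_i}'(t)s/V$.

If $\rho_{K_i}'(t)s\le0$, nonnegativity gives $x_i=o(s)$. If $\rho_{K_i}'(t)s>0$, the process restricted to $K_i$ is supercritical. The same expansion applies to its nonzero survival vector, which is a lower bound for $u$. This forces the second value.

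Finally, $\theta(t+s)=\int w\,(u\cdot d)\,d\mu_t+o(s)$, with the product over all types. Following subcritical lines of descent until they enter $K_i$ shows that $\int w\,(h^i\cdot d)\,d\mu_t=\int w\,(h\cdot d)\,d\tilde\mu$. Comparison with (5.1) finishes the proof. ∎

### 5.1 Proof of Proposition 5.1

**The exploration.** An unpaired half-edge of a discovered blob is *active*. If there is an active half-edge, choose one and reveal its partner, discovering the partner's blob if it is new. This is a *pairing step*, whose type is that of the chosen half-edge. If there is none, discover a new blob chosen proportionally to its weight. This is a *start*. Fix $U$ and consider the steps $i\le Un^{2/3}$. All estimates are uniform in this range.

Let $h^n\to h$ be the right Perron vector of the empirical matrix. Let $Y_i$ be the sum of $h^n$ over the active half-edges. Write $Y_i=S_i+J_i$, where $S$ collects the increments at pairing steps and $J$ those at starts. All increments are $O(n^{1/12})$. Since $Y\ge0$, and $J$ increases only when $Y=0$,
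$$J_i=-\min_{j\le i}S_j+O(n^{1/12}).\tag{5.2}$$

Let $N_\tau$ be the total number of half-edges of type $\tau$. The eigenvector equation reads
$$\sum_{\text{blobs}}d_{\bar\tau}\,(h^n\cdot d-h^n_{\bar\tau})=N_\tau\rho_nh^n_\tau.$$
At a pairing step of type $\tau$ there are $(1+o(1))n\nu_\tau$ possible partners. If $y$ of them are active, the conditional mean increment of $S$ is
$$\frac{N_\tau(\rho_n-1)h^n_\tau-\sum_{\text{discovered}}d_{\bar\tau}\,(h^n\cdot d-h^n_{\bar\tau}-h^n_\tau)-y\,(h^n_\tau+h^n_{\bar\tau})}{(1+o(1))\,n\nu_\tau}.\tag{5.3}$$

**A law of large numbers.** Let $g=O((w+|d|)^3)$. At each step, the value of $g$ on the new blob has bounded conditional second moment. By Hölder's inequality, the $o(n)$ discovered blobs contribute $o(n)$ to $\sum(w+|d|)^4$. So at a pairing step of type $\tau$, a new blob is found with probability $1-o(1)$, and the conditional mean of $g$ is $\mathbb E_\tau g+o(1)$.

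In particular $\sum_{\text{discovered}}|d|^2=O_p(n^{2/3})$, and (5.3) is $O_p(n^{-1/3})$. By Doob's inequality and (5.2), the quantities $S$, $J$, $Y$ and the number of starts are all $O_p(n^{1/3})$. The starts thus contribute $O_p(n^{1/3+1/4})=o_p(n^{2/3})$ to the sum of $g$.

Let $P_\tau(i)$ count the pairing steps of type $\tau$ up to step $i$. Doob's inequality gives
$$\sum_{\text{discovered}}g=\sum_\tau P_\tau(i)\,\mathbb E_\tau g+o_p(n^{2/3}).$$
In the same way, the vector counting active half-edges is $P(i)M-P(i)+o_p(n^{2/3})$. This vector is $O_p(n^{1/3})$, and $1$ is a simple eigenvalue of $M$. Therefore
$$P(i)=i\pi+o_p(n^{2/3}),\qquad\sum_{\text{discovered}}g=i\int g\,(h\cdot d)\,d\mu+o_p(n^{2/3}).\tag{5.4}$$

**The limit of the walk.** We have $\mathbb E_\tau[h\cdot\xi]=h_\tau$ and $h\cdot d=h\cdot\xi+h_{\bar\tau}$. So
$$\frac1{\nu_\tau}\int d_{\bar\tau}\,(h\cdot d-h_{\bar\tau}-h_\tau)\,(h\cdot d)\,d\mu=\operatorname{Var}_\tau(h\cdot\xi).$$
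By (5.4), the drift (5.3) at step $i$ is
$$\lambda'h_\tau n^{-1/3}-\frac in\operatorname{Var}_\tau(h\cdot\xi)+o_p(n^{-1/3}).$$
The conditional variance is $\operatorname{Var}_\tau(h\cdot\xi)+o(1)$. Sum over the steps using (5.4). The jumps are $o(n^{1/3})$, so the martingale functional central limit theorem gives
$$n^{-1/3}S_{\lfloor sn^{2/3}\rfloor}\xrightarrow{d}\Xi_s:=\sqrt V\,W_s+\kappa\lambda's-\tfrac12Vs^2 .$$
By Brownian scaling, the excursion lengths of $\Xi$ above its running minimum $\underline\Xi$ are distributed as $V^{-1/3}\gamma(\kappa V^{-2/3}\lambda')$.

**Components.** By (5.2), the rescaled pair $(Y,J)$ converges to $(\Xi-\underline\Xi,\,-\underline\Xi)$. In the limit, no start falls in a compact subinterval of an excursion, and a start falls in every interval on which $\underline\Xi$ is not constant. Almost surely $\underline\Xi$ is nonconstant in every neighbourhood of every zero of $\Xi-\underline\Xi$. Hence, as in [Ald], the rescaled durations of the components completed by step $Un^{2/3}$ converge to the lengths of the excursions completed by time $U$. By (5.4), their weights are their durations times $\int w\,(h\cdot d)\,d\mu$, up to $o_p(n^{2/3})$.

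It remains to see that the $j$ heaviest components are found early. Fix $\varepsilon>0$. By the convergence just proved, for a suitable $c$ they have weight at least $cn^{2/3}$ with probability at least $1-\varepsilon$. Given the graph, each start selects a given unexplored component of such weight with probability at least $c'n^{-1/3}$. So for large $\Gamma$, they are among the first $\Gamma n^{1/3}$ components with probability at least $1-2\varepsilon$.

Those of the first $\Gamma n^{1/3}+1$ starts that occur before step $Un^{2/3}$ add $O(\Gamma n^{1/3})$ to $J$ in expectation. For large $n$ the constant does not depend on $U$. On the other hand, $-\underline\Xi_U\to\infty$ as $U\to\infty$. So for large $U$ and $n$, the $j$ heaviest components are completed by step $Un^{2/3}$ with probability at least $1-3\varepsilon$. ∎

### 5.2 Proof of Lemma 5.2

We first show that in $T_t$,
$$\mathbb P(|\mathcal C|\ge j)=O(j^{-1/2}).\tag{5.5}$$
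Consider the branching process of clumps in a critical class $K$. Let $\Sigma$ be its total weight, and let $u_\tau=1-\mathbb E_\tau e^{-\Sigma/j}$. Irreducibility gives $\min u\ge c\max u$. For numbers $x_i\in[0,1]$,
$$1-\prod_i(1-x_i)\le\sum_ix_i-x_1x_2 .$$
Since $K$ is branching, it follows that
$$\pi\cdot u\le O(1/j)+\pi\cdot Mu-c\,(\min u)^2 .$$
As $\pi M=\pi$, we get $u=O(j^{-1/2})$. The clump of $o$ has finite mean weight and degree, so (5.5) follows.

Let $H_L(G)$ be the spanning subgraph of edges with $R(e)\le L$ and verdict keep. Let $\mathcal B$ be the event that all balls of radius $10L$ have size at most $n^\eta$. It is preserved by deleting edges. Call a vertex *heavy* if its component in $H_L(G)$ has more than $n^{1/10}$ vertices. On $\mathcal B$, heaviness is decided by revealing the edges at $O(n^{1/10+\eta})$ vertices. By (F2) and (5.5),
$$\mathbb P(\mathcal B,\ v\text{ is heavy})=O(n^{-1/20}).$$

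Call an edge $e=xy$ *short* if $x$ and $y$ are within distance $6L$ in $G-e$. Count the short edges for which $G-e$ satisfies $\mathcal B$ and has a heavy vertex in $B_{10L}(x)$. By the Mecke formula for the Poisson process of edges, their expected number is
$$O\big(n^{-1}\cdot n\cdot n^{2\eta}\cdot n^{-1/20}\big)=o(1).$$
Here we chose the heavy vertex first, then $x$, then $y$. So w.h.p. there is no such edge.

Let $v\in Z$. Choose an edge $e=xy$ of $B_{3L}(v)$ outside a breadth-first spanning tree of that ball. It is short. The ball $B_{10L}(x)$ of $G-e$ contains $v$, its neighbours, and the endpoints of all edges on which $H_L(G)$ and $H_L(G-e)$ differ. So the components of $v$ and its neighbours in $H_L(G)$ lie in the union of the components of $H_L(G-e)$ meeting this ball. That union has at most $n^{\eta+1/10}$ vertices.

Taking all $v\in Z$ gives a union of components of $H_L(G)$ with at most $n^{4\eta+1/10}\le n^{1/5}$ vertices. By Proposition 2.3(iv), it contains both endpoints of every edge on which $H_n$ or $\hat H$ differs from $H_L(G)$. ∎

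## 6 The forbidden degree process

This section proves Theorem 1.5.

### 6.1 The process is a local rule

The argument is a version of the propagation paths of [Mer]. An edge is kept if and only if neither endpoint is reset at or after its arrival. Whether $v$ is reset at the arrival of one of its edges is determined by the earlier edges at $v$, and by the earlier resets of $v$ and its neighbours.

Suppose that $B_{j+1}(e)$ is a tree, and follow these dependencies backwards in time from the endpoints of $e$. If they reach distance $j$, there are a path $v_0,\dots,v_j$ leading away from an endpoint of $e$ and edges $e_i\ni v_i$ with strictly decreasing labels. If there is no such chain, the order of the labels in $B_{j+1}(e)$ decides the fate of $e$, whatever lies outside.

Take as patterns all such balls without a chain, with pairwise disjoint dyadic intervals on their edges. By (F4), the expected number of chains in $\hat T_t$ is at most
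$$\frac{2\,t^j\,(t+2)^{j+1}}{(j+1)!}.$$
This bounds $\mathbb P(R(e)>j+1)$, so the process is a local rule.

For $k\le2$ components have at most two vertices, so assume $k\ge3$. We use a decoupling property from Section 4 of [Mer]. In a tree, until an edge $uv$ is removed, the process on the side of $v$ evolves as if $u$ were a leaf. Consequently, the resets of a vertex are determined by the labels of its edges and by the times at which these edges would be removed if that vertex were a leaf.

### 6.2 There is only one critical class

Suppose that $K\ne K'$ are critical classes, and let $j$ be large. Call an edge at distance $i\ge j$ from $o$ a *$K$-witness* if it lies in $\mathcal C$, has type in $K$, and is free in the $\lfloor i/3\rfloor$-truncated construction. The last condition holds for every free edge. Neither it nor the type depends on the edges at $o$.

By (3.2), $T_t$ contains a $K$-witness with probability at least $c/j$. By decoupling, a witness remains one when all other branches at $o$ are deleted. So a tree whose root has exactly one child contains a $K$-witness with probability at least $c/(tj)$. The same holds for $K'$.

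A root with exactly two children is never reset, and its two branches evolve independently. Hence $T_t$ contains witnesses of both kinds with probability at least $c'/j^2$. No cluster contains free edges of both classes, so one witness is frozen. It then lies in a special ball of radius greater than $i/3$. This violates $\mathcal G_{\lfloor j/3\rfloor}(o)$, so $c'/j^2=O(\delta^{j/3})$, a contradiction. Thus $q=1$.

### 6.3 The first transition is transversal if $k\ge5$

Attach to the root of $T_t$ two extra leaves, by edges labelled $y$ and $z$. Let $Q_t(y,z)$ be the probability that both edges are kept. Define $f_t(y)$ in the same way with one leaf. Both functions take values in $[e^{-t},1)$, and $Q_t$ is symmetric.

By decoupling, a planted path is kept if and only if each of its vertices keeps its path edges when its neighbours on the path are made leaves. View $Q_t$ as an operator on $L^2[0,1]$. Then (F4) gives
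$$\chi(t)=1+\sum_{j\ge1}t^j\,\langle f_t,Q_t^{\,j-1}f_t\rangle .$$
Put $\Lambda(t)=t\|Q_t\|$. The top eigenfunction is nonnegative and bounded, so $f_t$ dominates a positive multiple of it. Therefore
$$\chi(t)=\infty\ \text{ if }\Lambda(t)\ge1,\qquad\chi(t)\le1+\frac t{1-\Lambda(t)}\ \text{ if }\Lambda(t)<1.\tag{6.1}$$

For $t\le1$ we have $\Lambda(t)<1$. If $N$ is Poisson with mean at most $1.2$, then
$$\mathbb P(N\ge3)\le0.121,\qquad\mathbb P(N\ge2)\le0.338.$$
A root with two extra leaves and at most two other children is never reset. So $\|Q_t\|\ge0.879$ for $t\le1.2$, and $\Lambda(1.2)>1$.

Let $1\le t<t+s\le1.2$, and obtain $T_t$ from $T_{t+s}$ by thinning. Let $\Delta$ be the supremum over $y$ of the probability that a single extra leaf edge labelled $y$ has different removal times in the two trees.

Such a difference requires at least four children at the root of $T_{t+s}$. It also requires that one of them was thinned out, or else that one of them has a different removal time of its own. For a Poisson variable, $\mathbb E[N;N\ge4]=\mathbb E[N]\,\mathbb P(N\ge3)$. A union bound over the children gives
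$$\Delta\le0.121\,(s+1.2\,\Delta),\qquad\text{so}\quad\Delta\le0.15\,s.$$
With two extra leaves, three children are needed, and the same argument gives
$$|Q_{t+s}(y,z)-Q_t(y,z)|\le0.338\,(s+1.2\,\Delta)\le0.4\,s.$$
So $\Lambda$ is continuous on $[1,1.2]$, and
$$\Lambda(t+s)-\Lambda(t)\ge(0.879-1.2\cdot0.4)\,s\ge s/3 .$$

Let $t_k\in(1,1.2)$ be the unique solution of $\Lambda=1$ in this interval. By (6.1), $\chi<\infty$ on $(0,t_k)$ and $\chi(t_k)=\infty$. By continuity $\theta(t_k)=0$, so $t_k$ is critical.

Let $K$ be its critical class. For $t$ slightly below $t_k$, Lemma 3.1 and (6.1) give
$$c\sum_{j\ge0}\rho_K(t)^j\le\chi(t)\le1+\frac4{t_k-t}.$$
Hence $1-\rho_K(t)\ge c'(t_k-t)$, and $\rho_K'(t_k)>0$. By (5.1), $b_1>0$. The remaining assertions of Theorem 1.5 now follow from Theorem 1.4. ∎
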